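# Fried's conjecture fails in negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fried's conjecture predicts that the Ruelle zeta function of a negatively curved manifold, twisted by an acyclic unitary representation, computes Reidemeister torsion at $s=0$. We disprove it. Every closed hyperbolic 3-manifold has a finite cover carrying real-analytic metrics, arbitrarily close to the hyperbolic one, whose zeta function vanishes at $0$ for an acyclic character. When $b_1=1$, the value at $0$ also takes a continuum of incorrect nonzero values.

## 1. Introduction

Let $(\Sigma,g)$ be a closed oriented negatively curved manifold and $\chi$ a unitary character of $\pi_1\Sigma$. The Ruelle zeta function is
$$\zeta_{g,\chi}(s)=\prod_\gamma\bigl(1-\chi(\gamma)e^{-s\ell(\gamma)}\bigr),$$
where $\gamma$ runs over oriented primitive closed geodesics. It continues meromorphically to $\mathbb C$ [GLP, DZ]. Call $\chi$ *acyclic* if $H^*(\Sigma;\chi)=0$.

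One of the main themes of Deitmar's *Selberg zeta functions for spaces of higher rank* is that special values of such functions are topological invariants. The model is Fried's theorem [F1]: if $g$ is hyperbolic, $\dim\Sigma$ is odd and $\chi$ is acyclic, then $\zeta_{g,\chi}$ is holomorphic at $0$ and
$$|\zeta_{g,\chi}(0)|=\tau(\Sigma,\chi)>0,\tag{1}$$
where $\tau$ is the suitably normalized Reidemeister torsion. Fried [F2, F3] asked how far this extends. **Fried's conjecture** in negative curvature asserts that (1) holds for every negatively curved metric. It is a central case of the conjecture for Anosov flows discussed in [DGRS].

The best previous results that I know are these.

- The formula holds for odd-dimensional closed locally symmetric spaces of nonpositive curvature and any rank (Moscovici–Stanton [MS], completed by Shen [Sh]).
- Its analogue holds for large classes of Anosov flows on 3-manifolds (Sánchez-Morgado [SM]; Dang–Guillarmou–Rivière–Shen [DGRS]).
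- It holds near a hyperbolic metric on a 3-manifold, in a neighbourhood that depends on $\chi$ [DGRS].
- For the trivial character, which is not acyclic, the order at $0$ changes from $4-2b_1$ to $4-b_1$ under generic conformal perturbations of a hyperbolic 3-manifold (Cekić–Delarue–Dyatlov–Paternain [CDDP]).
- Chaubet–Dang [CD] and Bismut–Shen [BS] obtain deformation invariants by correcting the zeta value with a finite-dimensional torsion.

To my knowledge, no counterexample to (1) was known. Below, $(\Sigma,g_0)$ is a closed connected oriented hyperbolic 3-manifold. For a real harmonic 1-form $\omega$, put $\chi_\theta(\gamma)=\exp(i\theta\int_\gamma\omega)$.

**Theorem 1.** *Suppose $b_1(\Sigma)=1$, and let $\omega$ generate $H^1(\Sigma;\mathbb Z)$. There is a smooth family $g_{a,b,\theta}$ of real-analytic negatively curved metrics conformal to $g_0$, defined for $(a,b,\theta)$ near $0\in\mathbb R^3$, with $g_{0,0,0}=g_0$ and the following property. For $\theta\ne0$, the character $\chi_\theta$ is acyclic, the zeta function is holomorphic at $0$, and*
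$$\frac{\zeta_{g_{a,b,\theta},\chi_\theta}(0)}{\zeta_{g_0,\chi_\theta}(0)}=\begin{cases}1,&a\neq0,\\ b,&a=0.\end{cases}$$
*For $a=b=0$ it has a simple zero at $s=0$.*

Examples of such $\Sigma$ are mapping tori of pseudo-Anosov maps with no eigenvalue $1$ on first homology.

**Theorem 2.** *Suppose $\Sigma$ fibres over the circle. Every $C^\infty$ neighbourhood of $g_0$ contains a real-analytic metric $g$, conformal to $g_0$, such that $\zeta_{g,\chi}(0)=0$ for some acyclic character $\chi$ of finite order.*

By Agol's virtual fibring theorem [Ag], Theorem 2 applies to a finite cover of every closed hyperbolic 3-manifold. The theorems also disprove the conjecture for analytic contact Anosov flows. They do not contradict the corrected formulations of [CD, BS], but show that a correction is necessary.

In higher rank, closed geodesics come in families. As in [MS] and in Deitmar's §5.3, each Euler factor is then raised to the Euler characteristic of its family.

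**Corollary 3.** *In every odd dimension $\ge5$, some closed locally symmetric space of rank two has arbitrarily small analytic, nonpositively curved perturbations whose zeta function has a zero or a pole at $0$ for an acyclic unitary character.*

*Proof.* Take the product of one of the examples above with a closed hyperbolic manifold $Y$ of even dimension. The pulled-back character is acyclic. The families in the classes $(\gamma,1)$, $(1,\gamma')$ and $(\gamma,\gamma')$ are $Y$, $\Sigma$ and a circle, respectively. Only $Y$ has nonzero Euler characteristic, so the zeta function is a nonzero power of $\zeta_{g,\chi}$. ∎

**Method.** Near $s=0$, the zeta function contains a quadratic factor $s^2-es+c$. We show that $e$ and $c$ can be moved independently by changing the metric, and then make both vanish.

The use of conformal perturbations comes from [CDDP], as do several ingredients of §8. The operator $R$ in §3 is Rumin's differential [Ru]. The states $w_z$ in §4 are those of [DFG]. Lemma 6 is a version of the pairing formulas of [AZ, DFG, CDDP]. Lemma 8 uses analytic continuation of vectors in the spirit of [BR].

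## 2. Setting and quoted results

Write $\beta=b_1(\Sigma)$. Fix a real harmonic $\omega\neq0$ with integral periods such that $\chi_\theta$ is acyclic for all small $\theta\ne0$.

This condition holds for fibred classes, by the Wang sequence. It also holds if $\beta=1$. Indeed, Milnor's exact sequence then shows that $t-1$ is surjective on $H_1$ of the infinite cyclic cover. That $\mathbb C[t^{\pm1}]$-module is therefore torsion, so twisted $H_0$ and $H_1$ vanish for all but finitely many $e^{i\theta}$. Poincaré duality gives the other degrees.

Let $\Delta\ge0$ be the Laplacian and $\operatorname{av}$ the mean over $\Sigma$. Let $\mathcal E$ be the real span of the nonconstant real eigenfunctions. Its elements are analytic. Given finitely many $f_i\in\mathcal E$ and small $x$, set
$$g_x=\Bigl(1+\sum x_if_i\Bigr)^2g_0 .$$

Let $\mathrm{pr}:M\to\Sigma$ be the unit sphere bundle of $g_0$, with contact form $\alpha$. Since $\Sigma$ is parallelizable, $M\cong\Sigma\times S^2$. Rescaling covectors identifies the geodesic flow of $g_x$ with the Reeb flow of $\alpha_x=(1+\sum x_if_i)\alpha$. Let $\iota$ be contraction with its generator. On currents on $M$, define
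$$\nabla=d+i\theta\,\mathrm{pr}^*\omega\wedge,\qquad A=-(\nabla\iota+\iota\nabla).$$

A current is *horizontal* if $\iota$ kills it. Let $E_u^*$ be the conormal bundle of the weak unstable foliation. Let $\mathcal J$ be the flip $\xi\mapsto-\xi$ on $M$, and write $v^*=\overline{\mathcal J^*v}$.

We use the following published results.

**(A) Resonances** [GLP, DZ; twisted case in DGRS]. The resolvent $(s-A)^{-1}$ continues meromorphically to $\mathbb C$. Its poles are the *resonances*. The residue at $\lambda$ has finite rank, and its range consists of the currents with wavefront set in $E_u^*$ that are killed by a power of $A-\lambda$.

With $N_\gamma$ the linearized Poincaré map, the functions
$$\zeta_k(s)=\exp\Bigl(-\sum_\gamma\sum_{j\ge1}\frac{\chi_\theta(\gamma)^je^{-sj\ell(\gamma)}\operatorname{tr}\wedge^kN_\gamma^j}{j\,|\det(1-N_\gamma^j)|}\Bigr)$$
are entire, and $\zeta=\zeta_0\zeta_2\zeta_4/(\zeta_1\zeta_3)$. The order of $\zeta_k$ at $\lambda$ is the dimension of the horizontal degree-$k$ part of the above range. Reversing geodesics shows that $\zeta_k$ is even in $\theta$, and hence real for real $s$.

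Choose $\delta>0$ so that, at $(x,\theta)=0$, the only resonance in $|s|\le\delta$ is $0$. Put $\Pi=\frac1{2\pi i}\oint_{|s|=\delta}(s-A)^{-1}ds$. Let $\mathcal C^k$ be its range in degree $k$, and $C^k\subset\mathcal C^k$ the horizontal part. Then $\mathcal C^k=C^k\oplus\alpha_x\wedge C^{k-1}$.

**(B) Perturbation** [Bo; DGRS, §6; CDDP, §4]. For small $(x,\theta)$, there are no resonances on $|s|=\delta$, and $\dim\mathcal C^k$ is constant. For a smooth form $\phi$, the current $\Pi\phi$ depends smoothly on $(x,\theta)$. It also depends continuously in Hörmander's space $\mathcal D'_{\mathcal K}$, for a fixed closed cone $\mathcal K=-\mathcal K$ disjoint from its image under $\mathcal J$.

These statements come from anisotropic Sobolev spaces independent of $x$; the parameter $\theta$ only adds a term of order zero. It follows that the finite-dimensional operators below have smooth matrices, and that products $v\wedge v'^*$ are defined and vary continuously.

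**(C) Cohomology** [DR]. The complex $(\mathcal C^\bullet,\nabla)$ computes the twisted cohomology of $M$. The cited theorem concerns the resonance $0$; the other summands are acyclic by the definition of $A$.

**(D) Multiplicities** [CDDP]. At $(x,\theta)=0$, the dimensions of $C^0,C^1,C^2$ are $1,\ 2\beta,\ 2\beta+2$.

**(E) Local constancy** [DGRS, Theorem 2 and §6]. Fix $\theta$. Away from resonances, $\zeta(s)$ is continuous in $(s,x)$. On the set where $0$ is not a resonance, $\zeta(0)$ is locally constant in $x$.

The existence of a zero at $s=0$ will not depend on (E).

## 3. A quadratic factor

Put $P_k(s)=\det(s-A|C^k)$ and write $P_0=s-\sigma$. By (A) and (B), the coefficients of $P_k$ are smooth, real and even in $\theta$.

**Proposition 4.** *For small $(x,\theta)$, we have $P_2=P_1Q$ with $Q(s)=s^2-es+c$, and*
$$\zeta(s)=U(s)\,\frac{(s-\sigma)^2\,Q(s)}{P_1(s)},\tag{2}$$
*where $U$ is holomorphic and nowhere zero on $|s|\le\delta$. Moreover*
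$$\sigma=\theta^2\tilde\sigma,\qquad e=\theta^2\tilde e,\qquad c=\theta^2\tilde c,$$
*with $\tilde\sigma,\tilde e,\tilde c$ smooth real functions of $(x,\theta)$.*

*Proof.* Let $L=d\alpha_x\wedge$. The maps $L:C^1\to C^3$ and $L^2:C^0\to C^4$ are isomorphisms commuting with $A$. Hence (A) gives $\zeta=UP_0^2P_2/P_1^2$.

For horizontal $v$, let $d_Hv=\nabla v+\alpha_x\wedge Av$. This is horizontal, and $d_H$ commutes with $A$. For horizontal $v$ and $y$,
$$\nabla(v+\alpha_x\wedge y)=(d_Hv+Ly)-\alpha_x\wedge(Av+d_Hy).\tag{3}$$
In particular, $\nabla^2=0$ gives $d_H^2=LA$. Define
$$B=L^{-1}d_H:C^2\to C^1,\qquad R=A-d_HB:C^2\to C^2 .$$
On $C^1$ we have $Bd_H=A$, and hence $Rd_H=0$. By (3),
$$\nabla(v-\alpha_x\wedge Bv)=-\alpha_x\wedge Rv.\tag{4}$$

Equations (3) and (4) identify $\ker R$ with the closed elements of $\mathcal C^2$. Let $h^k$ be the twisted Betti numbers of $M$. By (C) and (D),
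$$\dim\ker R=h^2+\dim\mathcal C^1-(h^1+\dim\mathcal C^0-h^0)=2\beta+h^0-h^1+h^2 .$$
For $\theta=0$ we have $(h^0,h^1,h^2)=(1,\beta,\beta+1)$, so $R=0$. For $\theta\ne0$ all $h^k$ vanish, so $R$ has rank two. In both cases $\det(s-R)=s^{2\beta}Q(s)$ with $Q$ a monic quadratic, and $Q=s^2$ when $\theta=0$.

Next, $(s-R)(s-d_HB)=s(s-A)$ on $C^2$, and
$$\det(s-d_HB)=s^2\det(s-Bd_H)=s^2P_1.$$
Taking determinants gives $P_2=P_1Q$, and hence (2).

The functions $e$ and $c$ vanish at $\theta=0$. So does $\sigma$, because $A$ then kills constants. All three are even in $\theta$, so they are divisible by $\theta^2$. ∎

## 4. The hyperbolic metric

In this section $x=0$ and $\theta\ne0$ is small. On functions on $\Sigma$,
$$\nabla^*\nabla=\Delta-2i\theta\langle\omega,d\,\cdot\rangle+\theta^2|\omega|^2 .$$
Write its lowest eigenvalue as $u(2-u)$ with $u>0$ small, and let $\varphi$ be the eigenfunction of mean one. With $m=\operatorname{av}|\omega|^2$, perturbation of a simple eigenvalue gives
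$$u=\tfrac m2\theta^2+O(\theta^3),\qquad \varphi=1+\theta^2\varphi_2+O(\theta^3),\qquad\Delta\varphi_2=m-|\omega|^2 .$$
So if $\Delta f=\mu f$ with $\mu>0$, then
$$W(f):=\frac{\operatorname{av}(f|\varphi|^2)}{\operatorname{av}|\varphi|^2}=-\frac{2\theta^2}{\mu}\operatorname{av}(f|\omega|^2)+O(\theta^3).\tag{5}$$

Lift to the upper half-space $\mathbb H^3$, and gauge $\nabla$ to $d$ using a primitive of $\omega$. Currents then transform under the deck group by $\chi_\theta$.

Describe a unit vector at $o\in\mathbb H^3$ by $(p,q,t)$. Here $p,q\in\mathbb C$ are the backward and forward endpoints of its geodesic, and $t$ is arclength from the top of the semicircle. Möbius images of this chart cover $S\mathbb H^3$. The flow is generated by $\partial_t$, and $\mathcal J(p,q,t)=(q,p,-t)$.

Let $\mathcal P(o,p)=\operatorname{height}(o)/|o-p|^2$ be the Poisson kernel. Using $\alpha=-d_o\log\mathcal P(o,p)$, one finds
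$$\Phi:=\mathcal P(o,p)=\frac{e^{-t}}{|p-q|},\qquad \alpha=-d\log\Phi+2\operatorname{Re}\frac{dp}{q-p}.\tag{6}$$
Thus $d\alpha=\kappa+\bar\kappa$, where $\kappa=dp\wedge dq/(p-q)^2$ is closed. Both $\kappa$ and $\Omega=\Phi^2dp\wedge d\bar p$ are Möbius invariant.

We use Helgason's boundary value theorem (see [BaS]). For $z>0$, a solution of $\Delta\varphi=z(2-z)\varphi$ on $\mathbb H^3$ of at most exponential growth has the form
$$\varphi(o)=\pi^{-1}\int\mathcal P(o,p)^z\,T_z(p)\,d^2p$$
for a unique distributional conformal density $T_z$ on the boundary sphere.

Apply this with $z=u$ and $z=2-u$, and set $w_z=\Phi^{z-2}T_z(p)$. The probability measure on the fibre over $o$ is $\pi^{-1}\mathcal P^2d^2p$, so $w_z$ has fibre average $\varphi$. By uniqueness, $w_z$ transforms like $\varphi$. Its wavefront set lies in $E_u^*$, and $Aw_z=(z-2)w_z$.

Abbreviate $w=w_{2-u}$ and $T=T_{2-u}$, and let $D=\partial_p+u/(p-q)$. By (6),
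$$d_Hw=y_1+y_2,\qquad y_1=\Phi^{-u}(DT)\,dp,\qquad y_2=\Phi^{-u}(\bar DT)\,d\bar p .$$
Möbius maps are holomorphic, so $y_1$ and $y_2$ are separately equivariant. A second differentiation gives
$$d_Hy_2=\Phi^{-u}(D\bar DT)\,dp\wedge d\bar p-uw\bar\kappa .$$
In particular $y_2\neq0$, and similarly $y_1\ne0$. Define the nonzero currents
$$v_+=w_u\Omega,\qquad v_-=d_Hy_2+uw\kappa=\Phi^{-u}(D\bar DT)\,dp\wedge d\bar p+uw(\kappa-\bar\kappa).\tag{7}$$

**Lemma 5.** *At $x=0$ we have $\sigma=-u$ and $Q=s^2-u^2$, and $(s+u)^2$ divides $P_1$. Moreover $d_Hv_\pm=0$ and $Rv_\pm=\pm uv_\pm$.*

*Proof.* The currents $w,y_1,y_2,v_-$ have $A$-eigenvalue $-u$, and $v_+=\Phi^uT_u\,dp\wedge d\bar p$ has eigenvalue $u$. By (A) they lie in $C^\bullet$. Equation (6) gives $d_Hv_+=0$. Since $y_1\wedge\kappa=y_2\wedge\bar\kappa=0$,
$$d_Hv_-=-u(\kappa+\bar\kappa)\wedge y_2+u(y_1+y_2)\wedge\kappa=0 .$$
Hence $Rv_\pm=Av_\pm$, and all the claims follow. ∎

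Consequently $\tilde c(0,0)=\tilde e(0,0)=0$ and $\tilde\sigma(0,0)=-m/2$. In particular, **$\sigma\ne0$ for all small $(x,\theta)$ with $\theta\neq0$.**

## 5. The first variation of $Q$

Given $\mu\geq0$, put $n=\mu/4$ and let $\nu_\pm$ be the roots of $\nu^2-\nu+n$. Normalize Liouville measure as $d\mathfrak m=\pi^{-1}|p-q|^{-4}d^2p\,d^2q\,dt$.

**Lemma 6.** *If $\Delta f=\mu f$ and $z\in\{u,2-u\}$, then*
$$\int_Mf\,w_zw_z^*\,d\mathfrak m=\frac{\Gamma(z)^2}{\Gamma(z-\nu_+)\Gamma(z-\nu_-)}\int_\Sigma f|\varphi|^2 .$$

*Proof.* For $j\ge0$, define smooth functions on $\Sigma$ by
$$F_j(o)=\iint\Bigl(\frac{1-\xi\cdot\xi'}2\Bigr)^jw_z(o,\xi)\,\overline{w_z(o,\xi')}\,d\xi\,d\xi',$$
using the probability measure on the fibre. Then $F_0=|\varphi|^2$.

Let $p,q$ be the backward endpoints of $\xi,\xi'$. Let $\varrho$ be the squared hyperbolic sine of the distance from $o$ to the geodesic $pq$. The angle of parallelism gives
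$$\frac{1-\xi\cdot\xi'}2=\frac1{1+\varrho}=|p-q|^2\mathcal P(o,p)\mathcal P(o,q).$$
Thus $F_j=\pi^{-2}\iint K_j\,T_z(p)\overline{T_z(q)}\,d^2p\,d^2q$, with the smooth kernel
$$K_j=\bigl(\mathcal P(o,p)\mathcal P(o,q)\bigr)^z(1+\varrho)^{-j}=|p-q|^{-2z}(1+\varrho)^{-z-j}.$$

On functions of $\varrho$ we have $\Delta=-4\partial_\varrho\,\varrho(1+\varrho)\partial_\varrho$. Hence
$$\tfrac14\Delta K_j=(z+j)^2K_{j+1}-(z+j)(z+j-1)K_j .$$
This holds for $p\ne q$, and so everywhere by continuity. Therefore
$$\int fF_{j+1}=\frac{(z+j-\nu_+)(z+j-\nu_-)}{(z+j)^2}\int fF_j.\tag{8}$$

For $\phi\in C_c^\infty(\mathbb H^3)$, let $\hat\phi(p,q)$ be its integral along the geodesic $pq$. We claim that
$$j\int\phi K_j\,d\mathrm{vol}\longrightarrow\pi|p-q|^{-2z}\hat\phi(p,q)$$
with all derivatives in $(p,q)$. Near $p=q$, we have $(1+\varrho)^{-1}\le\frac12$ on $\operatorname{supp}\phi$, so the left side tends to $0$ with all derivatives, and $\hat\phi=0$. Elsewhere use Fermi coordinates about the geodesic, depending smoothly on $(p,q)$. The volume element is $\frac12d\varrho\,d\vartheta\,dt$, derivatives in $(p,q)$ do not fall on the powers of $1+\varrho$, and $j(1+\varrho)^{-z-j}d\varrho\to\delta_0$. This proves the claim.

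Since $w_zw_z^*=|p-q|^{4-2z}T_z(p)\overline{T_z(q)}$, it follows that
$$j\int_\Sigma fF_j\longrightarrow\int_Mf\,w_zw_z^*\,d\mathfrak m.\tag{9}$$
Now iterate (8) and apply Stirling's formula, using $\nu_++\nu_-=1$. ∎

For $\mu>0$ put
$$G(z)=\frac{\Gamma(z)\Gamma(z-1)}{\Gamma(z-\nu_+)\Gamma(z-\nu_-)},\qquad\Lambda(\mu)=\frac{G'(2)}{G(2)}+\frac1n .$$
Then $G(2)>0$, and Stirling's formula gives
$$\Lambda(\mu)=-\log\mu+O(1)\qquad(\mu\to\infty).\tag{10}$$
For $\Delta f=\mu f$ and a complex harmonic 1-form $\eta$, define
$$S_f(\eta)=nG(2)\operatorname{av}(f\,\eta\cdot\eta),\qquad\Lambda f=\Lambda(\mu)f,$$
where the dot product is complex bilinear. Extend both definitions linearly to $f\in\mathcal E$.

**Proposition 7.** *At $(x,\theta)=0$,*
$$\partial_{x_i}\tilde c=S_{f_i}(\omega),\qquad\partial_{x_i}\tilde e=-S_{\Lambda f_i}(\omega).$$

*Proof.* **Step 1: a variation formula.** Fix a small $\theta\ne0$. The eigenvalues $\pm u$ of $R$ are simple, so they continue to smooth eigenvalues $\lambda_\pm(x)$, which are the roots of $Q$. Let $\lambda(x)$ be one of them, with a continuous family of eigenvectors $v_x$ starting at $v=v_\pm$.

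By (4), the current $\tilde v_x=v_x-\alpha_x\wedge Bv_x$ satisfies $\nabla\tilde v_x=-\lambda(x)\alpha_x\wedge v_x$. For the dual connection, $\nabla v^*=\lambda(0)\alpha\wedge v^*$. Stokes' theorem for $\tilde v_x\wedge v^*$ gives
$$\int\bigl(\lambda(x)\alpha_x-\lambda(0)\alpha\bigr)\wedge v_x\wedge v^*=0 .$$
Thus the derivative of $\lambda$ in the direction $f=f_i$ is
$$\dot\lambda=-\lambda(0)\,\frac{\int f\alpha\wedge v\wedge v^*}{\int\alpha\wedge v\wedge v^*}.\tag{11}$$
The denominators are shown below to be nonzero. By linearity we may assume $\Delta f=\mu f$.

**Step 2: the root $u$.** We have $v_+\wedge v_+^*=w_uw_u^*\,\kappa\wedge\bar\kappa$, and $\alpha\wedge\kappa\wedge\bar\kappa$ is a nonzero constant multiple of $d\mathfrak m$. For $f=1$, Lemma 6 gives $(z-1)\int|\varphi|^2\ne0$. Therefore
$$\dot\lambda_+=-uG(u)W(f)=\frac{(n+u^2)^2-u^2}{u(1-u^2)}\,G(2+u)\,W(f).\tag{12}$$
The second equality uses $G(z+1)/G(z)=z(z-1)/(z^2-z+n)$ twice.

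**Step 3: the root $-u$.** Let
$$E=ww^*=|p-q|^{2u}T(p)\overline{T(q)},\qquad\square=(p-q)^2\partial_p\partial_q,\qquad D'=\partial_q+\frac u{q-p}.$$
The Leibniz rule gives $(\square-u)E=|p-q|^{2u}(p-q)^2(DT)(D'\bar T)$. Applying the antiholomorphic version gives
$$(\bar\square-u)(\square-u)E=|p-q|^{2u+4}(D\bar DT)(D'\bar D'\bar T).$$
We also have $(\kappa-\bar\kappa)^*=\kappa-\bar\kappa$ and $dp\wedge d\bar p\wedge d\bar q\wedge dq=|p-q|^4\kappa\wedge\bar\kappa$. So (7) yields
$$v_-\wedge v_-^*=\bigl[(\bar\square-u)(\square-u)E-2u^2E\bigr]\,\kappa\wedge\bar\kappa .$$

The operators $\square$ and $\bar\square$ are the two Casimir operators of the real group $\mathrm{PSL}_2(\mathbb C)$ acting on the space of geodesics. On $\mathbb H^3$, each Casimir is an invariant operator of order at most two that kills constants, so it is a multiple of $\Delta$. The transform $\phi\mapsto\hat\phi$ intertwines these actions.

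For $z>0$, this transform sends $\operatorname{height}^z$, of eigenvalue $z(2-z)$, to a positive multiple of $|p-q|^z$, of eigenvalue $z(2-z)/4$ for both $\square$ and $\bar\square$. Hence both Casimirs act on $\mathbb H^3$ as $\Delta/4$. By transposition, integration against $f\,d\mathfrak m$ replaces each of $\square,\bar\square$ by $n$.

Up to the fixed normalizing constant, we conclude that
$$\int f\alpha\wedge v_-\wedge v_-^*=\bigl((n-u)^2-2u^2\bigr)\int fE\,d\mathfrak m .$$
For $f=1$ the factor is $-u^2\neq0$. By (11) and Lemma 6,
$$\dot\lambda_-=-\frac{n^2-2nu-u^2}{u}\,G(2-u)\,W(f).\tag{13}$$

**Step 4: expansion.** Since $e=\lambda_++\lambda_-$ and $c=\lambda_+\lambda_-$, equations (12) and (13) give
$$\dot e=2n^2G(2)W(f)\bigl(\Lambda(\mu)+O(u)\bigr),\qquad\dot c=-2n^2G(2)W(f)\bigl(1+O(u)\bigr).$$
Divide by $\theta^2$, insert (5), and let $\theta\to0$. ∎

As a check, the leading terms of (12) and (13) cancel. They must, because $e(x,0)=0$, which §3 proved by an independent topological argument.

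## 6. The square of a harmonic form has infinite spectrum

**Lemma 8.** *If $\eta\ne0$ is a complex harmonic 1-form on $\Sigma$, then $\eta\cdot\eta$ is not a finite sum of Laplace eigenfunctions.*

*Proof.* Suppose it is. Put $m'=\operatorname{av}(\eta\cdot\eta)$. Then $2\eta\cdot\eta-2m'=-\Delta\psi$ for a finite sum $\psi$ of eigenfunctions.

On $\mathbb H^3$ write $\eta=dh$, with $h$ harmonic and Lipschitz. The function $\rho(t)=t\coth t-1$ satisfies $\rho''+2\coth t\,\rho'=2$. Therefore
$$k_o=(h-h(o))^2-\psi-m'\rho(d(o,\cdot))$$
is harmonic, and $|k_o|\le C(1+d(o,\cdot))^2$ uniformly in $o$.

Evaluate $h-h(o)$, $k_o$ and $\psi$ at $\exp_o(t\xi)$. This defines functions $H_t,K_t,\Psi_t$ of $(o,\xi)\in M$, with
$$H_t^2=K_t+\Psi_t+m'\rho(t).\tag{14}$$
We continue this identity to the strip $|\operatorname{Im}t|<\pi/2$ and estimate it at $t_\pm=\pm i(\pi/2-\varepsilon)$. Norms are in $L^2$ of the Liouville probability measure.

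*The term $K_t$.* Put $z=\tanh(t/2)$, which maps the strip onto the unit disc. Separation of variables for harmonic functions on $\mathbb H^3$ gives
$$K_t=\sum_{l\ge0}z^l\phi_l(z^2)Y_l,\qquad\phi_l={}_2F_1(l,-\tfrac12;l+\tfrac32;\,\cdot\,),$$
where $Y_l$ is a spherical harmonic of degree $l$ on each fibre. By Euler's integral, $\phi_l(z^2)$ is an average of $\sqrt{1-rz^2}$ over $r\in[0,1]$. Hence
$$|\phi_l(z^2)|\le\sqrt2,\qquad\phi_l(|z|^2)\ge\sqrt{1-|z|^2}.$$
By orthogonality, $K_t$ continues to the strip as a holomorphic $L^2$-valued function, and
$$\|K_t\|\le\sqrt2\,(1-|z|^2)^{-1/2}\,\|K_{2\operatorname{artanh}|z|}\| .$$
In particular $\|K_{t_\pm}\|=O(\varepsilon^{-1/2}\log^2\varepsilon)$. The same argument continues $H_t$.

*The term $\Psi_t$.* Under the geodesic flow, a normalized eigenfunction of eigenvalue $1+r^2$ has autocorrelation $\sin(rt)/(r\sinh t)$. This is holomorphic for $|\operatorname{Im}t|<\pi$. So its spectral measure has exponential moments of every order below $\pi$, given by the same formula. By the spectral theorem, $\Psi_t$ continues to our strip, and $\|\Psi_{t_\pm}\|^2=O(\varepsilon^{-1})$.

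Thus (14) holds throughout the strip as an identity in $L^1$. It gives
$$\|H_{t_\pm}\|^2=\|H_{t_\pm}^2\|_{L^1}=O(\varepsilon^{-1/2}\log^2\varepsilon).\tag{15}$$

*The exact size of $H_t$.* Let $m''=\operatorname{av}|\eta|^2>0$. We have $-\Delta|h-h(o)|^2=2|\eta|^2$. Taking spherical means and averaging over $o$ shows that $N(t)=\|H_t\|^2$ satisfies $N''+2\coth t\,N'=2m''$ for real $t$. Since $N$ is smooth and $N(0)=0$, we get $N=m''\rho$.

Invariance of Liouville measure gives $\|H_t-H_{t'}\|^2=N(t-t')$ for real $t,t'$. Polarizing and continuing analytically,
$$\langle H_t,H_{\bar t'}\rangle+\langle H_{t'},H_{\bar t}\rangle=m''\bigl(\rho(t)+\rho(t')-\rho(t-t')\bigr).$$
At $(t,t')=(t_+,t_-)$ this says
$$\|H_{t_+}\|^2+\|H_{t_-}\|^2\sim\frac{\pi m''}{2\varepsilon},$$
which contradicts (15). ∎

By Lemma 8 and (10), we can choose real eigenfunctions $f_1,f_2$ with $S_{f_i}(\omega)\ne0$ and $\Lambda(\mu_1)\ne\Lambda(\mu_2)$. Proposition 7 then gives
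$$\det\frac{\partial(\tilde c,\tilde e)}{\partial(x_1,x_2)}(0,0)\ne0.\tag{16}$$

## 7. Proof of Theorem 1

Let $\beta=1$ and use the two functions just chosen. For $\theta\ne0$ we have $\sigma\ne0$, so $d_H^2=LA$ shows that $d_H$ is injective on $C^0$. Hence $P_1=(s-\sigma)(s-r)$, where $r=\operatorname{tr}(A|C^1)-\sigma$ is smooth in $(x,\theta)$. Formula (2) becomes
$$\zeta(s)=U(s)\,\frac{(s-\sigma)(s^2-es+c)}{s-r}.\tag{17}$$

By (16), the functions $(a,\tilde e,\theta)$ with $a=\tilde c$ are coordinates near the origin. At $a=\tilde e=0$ and $\theta\ne0$, formula (17) gives $\zeta(0)=0$. This already disproves (1).

To find the other values, work in a small coordinate cube and fix $\theta\ne0$. Put $Z=\zeta_{g_0,\chi_\theta}(0)$ and $V=U(0)\sigma\neq0$. By (E) and Cauchy's formula on $|s|=\delta$, the function $V$ is continuous in $x$.

Consider the continuous function $r/(Vc)$ on $\{a\ne0\}$. Where it is nonzero, $0$ is not a resonance, so it equals $1/\zeta(0)$ and is locally constant by (E). Its nonzero level sets are therefore open and closed. Hence it is constant on each half-square $\{a<0\}$ and $\{a>0\}$.

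By Lemma 5, the point $x=0$ has $a=-u^2/\theta^2<0$, $\tilde e=0$ and $r=-u$. So $r=Vc/Z$ on $\{a<0\}$, and $r$ vanishes on $\{a=0\}$.

Letting $\theta$ vary, we get $r=aN$ with $N$ smooth and real on the cube. For fixed $\theta\neq0$, the function $r/(Vc)=N/(\theta^2V)$ extends continuously across $a=0$. Therefore
$$\theta^2V=ZN$$
on the whole square. At $x=0$ we have $N=\theta^2/u$, so $N(0)=2/m\ne0$. Thus $(a,b,\theta)$ with $b=N\tilde e$ are also coordinates near the origin. They define the family $g_{a,b,\theta}$.

If $a\ne0$, then $r\ne0$ and $\zeta(0)=Vc/r=Z$. If $a=0$, then $r=c=0$, so
$$\zeta(s)=U(s)(s-\sigma)(s-e),\qquad\zeta(0)=Ve=Zb .$$
When $b=0$ the zero is simple, because $\sigma\ne0$. ∎

## 8. Proof of Theorem 2

By Theorem 1, with $\theta\in2\pi\mathbb Q$, we may assume $\beta\ge2$. We again arrange that $Q=s^2$. The new task is to ensure that $P_1$ has at most a simple zero at $0$.

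### Step 1: choosing $\omega$ and a third direction

Let $\mathcal S=\{S_f:f\in\mathcal E\}$, a finite-dimensional space of quadratic forms. By Lemma 8, its members have no common nonzero complex zero. Hence $\dim\mathcal S\ge2$, and by Bertini's theorem $\det$ is not identically zero on $\mathcal S$.

The evaluations $S\mapsto S(\omega)$ span $\mathcal S^*$, while $\det$ has only finitely many linear factors. So, for $\omega$ outside a proper algebraic set, some nondegenerate $S_f$ satisfies $S_f(\omega)=0$.

The kernel of $f\mapsto S_f$ is not $\Lambda$-invariant. Otherwise $\Lambda$ would act on $\mathcal S$ with infinitely many eigenvalues, by Lemma 8 and (10). Choose $f'$ with $S_{f'}=0$ and $S_{\Lambda f'}\ne0$.

The rational classes in a nonempty open cone of $H^1(\Sigma;\mathbb R)$ are fibred. Choose an integral fibred $\omega$ outside the algebraic set above, with $S_{\Lambda f'}(\omega)\ne0$. Adding a multiple of $f'$ to $f$ gives $f_3\in\mathcal E$ such that
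$$S_{f_3}\text{ is nondegenerate},\qquad S_{f_3}(\omega)=S_{\Lambda f_3}(\omega)=0 .$$

Take $f_1,f_2$ as in (16). The implicit function theorem solves $\tilde c=\tilde e=0$ by $x=x(\varepsilon,\theta)$ with $x_3=\varepsilon$. By Proposition 7,
$$x(\varepsilon,0)=(0,0,\varepsilon)+O(\varepsilon^2).$$

### Step 2: two pairings at the origin

For any small $(x,\theta)$, define on $C^1$
$$[y,y']=\int_M\alpha_x\wedge d\alpha_x\wedge y\wedge y'^* .$$
This varies continuously by (B). The flow preserves $\alpha_x$ and $\mathcal J$ reverses the flow, so $[Ay,y']=[y,Ay']$.

Now let $(x,\theta)=0$. For a complex harmonic form $\eta=dh$, let $h_\infty$ be the boundary value of $h$, with $z=2$. The deck group changes $h_\infty$ by constants. So $\partial h_\infty$ and $\bar\partial h_\infty$, pulled back by $p$, lie in $C^1\cap\ker A$.

Harmonic distributions on $S^2$ are constant. Hence these currents span a space of dimension $2\beta$, which is all of $C^1$. For the same reason, the closed elements of $C^1$ are the currents $dh_\infty$, and $\eta\mapsto V_\eta=\partial\bar\partial h_\infty$ is an isomorphism onto $dC^1$. Differentiating the Poisson formula gives the fibre moment
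$$\int\xi\,h_\infty\,d\xi=-\eta/2.\tag{18}$$

*(i) If $y=dh_\infty\ne0$, then $[y,y]\neq0$.* Write $y=\mathrm{pr}^*\eta+dk$, where $k=h_\infty-h$ descends to $M$. The term $dk^*$ in $y^*$ contributes zero by Stokes, because $d\alpha^2\wedge y$ is a horizontal 5-form. Also $\alpha\wedge d\alpha\wedge\mathrm{pr}^*(\eta\wedge\bar\eta)=0$, because $d\alpha$ vanishes on the fibres. One more integration by parts gives
$$[y,y]=\int k\,\bar\eta(\xi)\,\alpha\wedge d\alpha^2 .$$
By (18), this is a nonzero multiple of $\int|\eta|^2$.

*(ii) The form $\int f_3\,\alpha\wedge V\wedge V'^*$ is nondegenerate on $dC^1$.* Write $V_\eta=w_0\Omega$, where $w_0=\Phi^{-2}\partial_p\partial_{\bar p}h_\infty$. On each fibre, $w_0=-\Delta_{S^2}h_\infty$. So $w_0$ has mean zero and, by (18), first moment $\eta$.

Apply the proof of Lemma 6 with $z=0$, starting from $F_1=-|\eta|^2/2$. For an eigenfunction $f$, equations (8) and (9) give
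$$\int f\,w_0w_0^*\,d\mathfrak m=-\tfrac12\,nG(2)\int f|\eta|^2 .$$
The form in question is therefore a nonzero multiple of the Hermitian extension of $S_{f_3}$, which is nondegenerate.

### Step 3: no isotropic vectors in the kernel

We claim that for small $\varepsilon\ne0$, at the parameter $(x(\varepsilon,0),0)$,
$$y\in C^1,\quad Ay=0,\quad[y,y]=0\quad\Longrightarrow\quad y=0.\tag{19}$$

Suppose there are nonzero counterexamples $y_\varepsilon$ along a sequence $\varepsilon\to0$. By (i) and compactness, $dy_\varepsilon\ne0$ eventually.

The current $d\alpha_x\wedge dy_\varepsilon$ lies in $C^4=\mathbb C\,d\alpha_x^2$. Its integral against $\alpha_x$ equals $\int d\alpha_x^2\wedge y_\varepsilon=0$, so it vanishes. Likewise $d\alpha\wedge V'=0$ for every $V'\in dC^1$ at the origin. Both $dy_\varepsilon$ and $V'^*$ are exact, so Stokes' theorem gives
$$\int\alpha_x\wedge dy_\varepsilon\wedge V'^*=0=\int\alpha\wedge dy_\varepsilon\wedge V'^*.\tag{20}$$

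By (C), the map $d:\mathcal C^1\to\mathcal C^2$ has constant rank along $\theta=0$. So a subsequence of the normalized $dy_\varepsilon$ converges to a nonzero $V\in d\mathcal C^1=dC^1\oplus\mathbb C\,d\alpha$ at the origin. Since $d\alpha\wedge V=0$, we have $V\in dC^1$.

Subtract the two identities in (20), divide by $\varepsilon$, and pass to the limit. This gives $\int f_3\,\alpha\wedge V\wedge V'^*=0$ for all $V'$, contradicting (ii). So (19) holds.

Fix such an $\varepsilon$. By compactness, (19) also holds at $(x(\varepsilon,\theta),\theta)$ for small $\theta$. At these parameters, $A|C^1$ has no nontrivial Jordan block at $0$. Indeed, $y=Ay'$ and $Ay=0$ imply $[y,y]=[y',Ay]=0$, and hence $y=0$.

### Step 4: the kernel has dimension at most one

Let $\theta\ne0$, and let $y\in C^1$ satisfy $Ay=0$. Since $\sigma\neq0$, the operator $A$ is invertible on $C^0$ and on $C^4$.

If $\nabla y=0$, acyclicity gives $y=\nabla w$ with $w\in C^0$. Then $Aw=-\iota y=0$, so $y=0$. Thus $\nabla$ is injective on $\ker(A|C^1)$.

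Next, $\nabla(\alpha_x\wedge\nabla y)=L\nabla y$ lies in $\ker(A|C^4)=0$. So $\alpha_x\wedge\nabla y$ is exact, and (3) and (4) show that $\nabla y\in\operatorname{im}R$. Also $R\nabla y=Rd_Hy=0$. Therefore $\ker(A|C^1)$ embeds in $\ker(R|\operatorname{im}R)$.

As $x$ varies, $R|\operatorname{im}R$ is a smooth family of $2\times2$ matrices with determinant $c$. By (16), $d_xc\ne0$. The differential of the determinant vanishes at the zero matrix, so none of these matrices is zero. Hence $\dim\ker(A|C^1)\le1$.

### Conclusion

At $(x(\varepsilon,\theta),\theta)$ with small $\theta\ne0$, Steps 3 and 4 show that $P_1$ has at most a simple zero at $0$, while $Q=s^2$. By (2), $\zeta(0)=0$. Both $\varepsilon$ and $\theta$ can be taken arbitrarily small, with $\theta\in2\pi\mathbb Q$. ∎
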